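\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\BG}{\overline{B\Gamma}{}^{\,r}_{n}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\p}{\partial}

\begin{document}

\title[Connectivity of Haefliger's space]
{Connectivity of Haefliger's classifying space for foliations
of finite differentiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Haefliger and Thurston conjectured that the classifying space for framed
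$C^r$ foliations of codimension $n$ is $2n$-connected. For integers
$r\ge2$ we show that its homotopy group in degree $n+m$ vanishes whenever
$(r-1)(m+1)<n$. In class $C^2$ the space is therefore $(2n-2)$-connected.
This proves the conjectured vanishing in that class in all degrees but
the last two; Tsuboi's earlier range ends near $4n/3$. As applications,
the discrete and the topological group of $C^2$ diffeomorphisms of a closed
$n$-manifold have the same homology up to degree $n-2$, and on a closed
manifold every plane field of rank less than half the dimension is
homotopic to a $C^2$ foliation.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{S:intro}

Foliations of codimension $n$ and class $C^r$ are special cases of
Haefliger structures, which are classified by a space $B\Gamma^r_n$.
Taking the normal bundle defines a map $B\Gamma_n^r\to BO(n)$. Its
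homotopy fibre $\BG$ classifies the structures with framed normal bundle.
The homotopy groups of $\BG$ contain the obstructions to deforming a plane
field into a foliation \cite{Hae,ThFol}. By the theorem of Mather and
Thurston they also govern the difference between the homology of a
diffeomorphism group with its usual topology and with the discrete one.

The secondary characteristic classes of foliations begin in degree
$2n+1$. The Haefliger--Thurston conjecture says that there is no homotopy
below this degree, i.e.\ that $\BG$ is $2n$-connected; see \cite{ThDiff}
and \cite[Section 1]{Nar}. Haefliger \cite{Hae} showed that the space is
$n$-connected. It is $(n+1)$-connected for $r=\infty$ by Thurston
\cite{ThDiff}, and for finite $r\ne n+1$ by Mather \cite{MaCom}.
Tsuboi \cite{TsC1} proved that it is contractible for $r=1$. For finite
$r\ge2$ the widest established range known to me is also due to Tsuboi
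\cite{TsHom}. In the form quoted in \cite{Nar}, the condition
for $(n+m)$-connectivity is
\begin{equation}\label{E:tsuboi}
r<\frac{n+1}{m}-1 .
\end{equation}
In class $C^2$, the classical setting for Bott's vanishing theorem and the
Godbillon--Vey class, this allows $m\le n/3$. The conjecture asks for
$m\le n$.

The main result of this article (Theorem~\ref{T:main}) is that for every
integer $r\ge2$
\begin{equation*}
\pi_{n+m}\bigl(\BG\bigr)=0\qquad\text{if}\qquad (r-1)(m+1)<n .
\end{equation*}
For fixed $r$ the range of $m$ thus grows like $n/(r-1)$ instead of
$n/(r+1)$. In class $C^2$ we obtain
\begin{equation*}
\pi_k\bigl(\overline{B\Gamma}{}^{\,2}_n\bigr)=0\qquad\text{for all }k\le 2n-2 .
\end{equation*}
This is not the whole conjecture. The method does not decide the degrees
$2n-1$ and $2n$ in class $C^2$, and it gives nothing for $r=\infty$. When
$n$ is small compared with $r^2$, the ranges of Mather and Tsuboi can be
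larger than ours.

The proof constructs a null-bordism explicitly. The first nonzero homology
group of $\BG$ is generated by compactly supported foliated products over
$m$-manifolds $N$ which immerse in $\R^m$. We extend such a product over
the open cone on $N$ and wind the cone around an $n$-torus. At distance
$R$ from the vertex, the holonomy along a path of unit length has size
$1/R$. About $R^{m+1}$ copies of its support must find room in an
$n$-dimensional transversal, so we shrink them to diameter
$\delta=R^{-(m+1)/n}$. The $C^r$ size of the holonomy then becomes
$R^{-1}\delta^{1-r}$, which tends to zero exactly if $(r-1)(m+1)<n$.
Under this condition the end of the cone can be closed by a linear
foliation of the torus.

Several ingredients have precedents. Pushing a cycle into ever smaller
boxes, and balancing their number against the growth of the $C^r$ norm, is
the idea behind the second part of \cite{MaCom} and behind
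\cite{TsHom,TsC1}. These papers work with chains of the diffeomorphism
group. Here the cycle is never cut into pieces, and the whole infinite
process is contained in one foliation. The immersion of a punctured
manifold is familiar from Kirby's torus trick \cite{Kir}. The lattice we
use is classical in the geometry of numbers, and algebraic lattices play a
related role in McSwiggen's examples of wandering domains \cite{McS}.

The article is organized as follows. Section~\ref{S:setup} recalls the
classifying spaces and the theorems we need about them.
Section~\ref{S:diff} introduces the homology classes to be studied. The
results are stated in Section~\ref{S:results} and proved in
Section~\ref{S:proofs}. Sections~\ref{S:groups} and~\ref{S:planes} contain
the applications. The derivative estimates are carried out in the
appendix.

One further paper should be mentioned. The preprint \cite{MeHT} announced
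$(2n-1)$-connectivity in every class $C^r$. The later accounts
\cite{Nar,NY} treat the problem as open and refer to Tsuboi's theorems for
finite differentiability. Nothing from \cite{MeHT} is used here.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Haefliger structures and foliated products}\label{S:setup}

Throughout, $r\ge2$ is an integer, manifolds are smooth, and homology has
integer coefficients.

\subsection{The classifying space}

A Haefliger structure of codimension $n$ and class $C^r$ on a space is given
by continuous local maps to $\R^n$ which are related by a cocycle of germs
of $C^r$ diffeomorphisms. The derivatives of these germs define its normal
bundle. By a \emph{framed structure} we mean such a structure together with
a continuous trivialization of the normal bundle. A $C^r$ foliation of
codimension $n$ with trivialized normal bundle is an example.

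Framed structures pull back under continuous maps and are classified by
maps to $\BG$. A classifying map which has been chosen on a subcomplex can
be extended to the whole complex. For these facts and for the next theorem
see \cite{Hae}.

\begin{theorem}[Haefliger]\label{T:hae}
The space $\BG$ is $n$-connected.
\end{theorem}

\subsection{Foliated products}\label{SS:products}

For a topological group $G$ let $G^\delta$ be the underlying discrete group,
and let $\overline{BG}$ be the homotopy fibre of $BG^\delta\to BG$. It
classifies flat $G$-bundles with a topological trivialization. From now on
$G=\Diff^r_c(\R^n)$ is the group of compactly supported $C^r$
diffeomorphisms.

Let $X$ be a closed connected manifold with universal cover $\widetilde X$.
Up to homotopy, a map $X\to\overline{BG}$ is given by a homomorphism
$\rho:\pi_1(X)\to G$ and a continuous map
\begin{equation}\label{E:equiv}
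h:\widetilde X\to G,\qquad h(\gamma x)=h(x)\circ\rho(\gamma)^{-1}.
\end{equation}
Since $X$ is compact, all $h(x)$ are supported in one compact set. The local
maps $(x,y)\mapsto h(x)^{-1}(y)$ define a Haefliger structure $\F$ on
$X\times\R^n$, which is framed by their derivatives in $y$. It is called a
\emph{foliated product}. Outside a compact set it is the \emph{horizontal}
structure $\F_0$, defined by the projection to $\R^n$.

The structure $\F_0$ is classified by a constant map. Hence $\F$ is
classified by a map $X\times\R^n\to\BG$ which is constant outside a compact
set, that is, by a map $X\to\Omega^n\BG$. For the universal foliated product
this construction gives
\[
\alpha:\overline{BG}\longrightarrow\Omega^n\BG .
\]

\begin{theorem}[Mather, Thurston]\label{T:MT}
(a) The map $\alpha$ induces an isomorphism in homology.

(b) If $M$ is a closed $n$-manifold, then $\overline{B\Diff^r(M)}$ has the
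homology of the space of sections of a fibration over $M$ with fibre $\BG$.
\end{theorem}

See \cite{ThDiff,MaHom}. A geometric proof, valid for every integer
$r\ge1$, is given in \cite{MeMT}; the statements are in Section~1.2 there.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Difference classes and flat potentials}\label{S:diff}

\subsection{Difference classes}

Let $Y$ be an oriented $k$-manifold without boundary. Let $\F$ and $\F'$ be
framed structures on $Y$ which coincide outside a compact set $C$. Choose a
compact $k$-dimensional submanifold $Y_1$ with $C$ in its interior. The
double $Y_1\cup(-Y_1)$ is a closed oriented manifold. It carries a framed
structure which is $\F$ on the first half and $\F'$ on the second. Near the
seam this structure is pulled back from $Y$ by the folding map.

\begin{definition}
The \emph{difference class} $\Delta(\F,\F')\in H_k(\BG)$ is the image of the
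fundamental class of the double under the classifying map.
\end{definition}

\begin{lemma}\label{L:diff}
(a) The class $\Delta(\F,\F')$ does not depend on $Y_1$. In particular it is
unchanged if $Y$ is replaced by an open neighbourhood of $C$.

(b) Let $Y$ be the boundary of an oriented manifold $W$. If $\F$ and $\F'$
extend to framed structures on $W$ which coincide outside a compact subset
of $W$, then $\Delta(\F,\F')=0$.
\end{lemma}

\begin{proof}
Choose a classifying map $f$ for $\F$. Restrict it to the complement of a
relatively compact neighbourhood of $C$, and extend the restriction to a
classifying map $f'$ for $\F'$. Let $z$ be the locally finite fundamental
cycle of a triangulation of $Y$. Then $f_\#z-f'_\#z$ is a finite cycle,
because the simplices on which $f=f'$ cancel. It represents
$\Delta(\F,\F')$, and this gives (a). In (b) make the same choices on $W$,
and let $w$ be its locally finite fundamental chain. Then $f_\#w-f'_\#w$ is
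a finite chain with boundary $f_\#z-f'_\#z$.
\end{proof}

Let $\F$ be a foliated product over a closed oriented $m$-manifold $X$. By
the definition of $\alpha$, the composite of $\alpha_*$ with the homology
suspension,
\begin{equation}\label{E:susp}
H_m(\overline{BG})\longrightarrow H_m(\Omega^n\BG)
\longrightarrow H_{n+m}(\BG),
\end{equation}
sends the class of $X$ to $\Delta(\F,\F_0)$. Signs which depend on
orientation conventions will play no role.

\subsection{Flat potentials}

Let $N$ be an $m$-manifold without boundary, together with an immersion
$(x_1,\dots,x_m):N\to\R^m$. The functions $x_i$ are local coordinates near
every point. They orient $N$, and the vector fields $\p_{x_i}$ are globally
defined. We regard a map $N\times\R^n\to\R^n$ as a vector field on
$N\times\R^n$ tangent to the second factor.

\begin{definition}\label{D:pot}
A \emph{flat potential} of dimension $m$ consists of such an immersed
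manifold $N$ and of compactly supported $C^r$ maps
$A_1,\dots,A_m:N\times\R^n\to\R^n$ with
\begin{equation}\label{E:flat}
[\,\p_{x_i}+A_i,\ \p_{x_k}+A_k\,]=0,\qquad 1\le i,k\le m .
\end{equation}
\end{definition}

The fields $\p_{x_i}+A_i$ are tangent to a $C^r$ foliation $\F_A$ of
$N\times\R^n$. We frame its normal bundle by the coordinate fields
$\p_{y_1},\dots,\p_{y_n}$ of $\R^n$. Outside a compact set $\F_A$ is the
horizontal structure. Hence a flat potential has a class
\[
[A]:=\Delta(\F_A,\F_0)\in H_{n+m}(\BG).
\]

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Vanishing results}\label{S:results}

\begin{proposition}\label{P:gen}
Let $m\ge1$ and assume that $\BG$ is $(n+m-1)$-connected. Then
$H_{n+m}(\BG)$ is generated by the classes of flat potentials of
dimension $m$.
\end{proposition}

\begin{theorem}\label{T:vanish}
Let $m\ge1$ and $(r-1)(m+1)<n$. Then $[A]=0$ for every flat potential $A$ of
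dimension $m$.
\end{theorem}

Both statements are proved in the next section. For $n\ge r$ put
\begin{equation}\label{E:ell}
\ell=\ell(n,r):=\Bigl\lfloor\frac{n-r}{r-1}\Bigr\rfloor .
\end{equation}
This is the largest integer $m$ with $(r-1)(m+1)<n$. Note that
$\ell(n,2)=n-2$.

\begin{theorem}\label{T:main}
(a) For all integers $n\ge r\ge2$ the space $\BG$ is $(n+\ell)$-connected.

(b) For every $n\ge2$ the space $\overline{B\Gamma}{}^{\,2}_n$ is
$(2n-2)$-connected.
\end{theorem}

\begin{proof}
By Theorem~\ref{T:hae} the space is $n$-connected. Let $1\le m\le\ell$ and
assume that it is $(n+m-1)$-connected. Proposition~\ref{P:gen} and
Theorem~\ref{T:vanish} give $H_{n+m}(\BG)=0$. By the Hurewicz theorem
$\pi_{n+m}(\BG)=0$. Part (a) follows by induction, and (b) is the case $r=2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The proofs}\label{S:proofs}

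\subsection{Representing classes by flat potentials}

In general the tangent field of a $C^r$ foliation is only of class
$C^{r-1}$. The following normal form avoids this loss.

\begin{lemma}\label{L:smooth}
Let $X$, $\rho$, $h$ be as in \eqref{E:equiv}, and let $x_*\in X$. Then $h$
is homotopic, through maps satisfying \eqref{E:equiv}, to a map $h'$ with
the following properties.

(a) Locally $h'(x)=\sum_\nu\varphi_\nu(x)g_\nu$ is a finite convex
combination of fixed elements $g_\nu\in G$ with smooth coefficients
$\varphi_\nu$.

(b) The map $h'$ is locally constant over a neighbourhood of $x_*$.
\end{lemma}

\begin{proof}
The diffeomorphism $h(x')h(x)^{-1}$ does not change when the same deck
transformation is applied to $x$ and $x'$. By compactness we can cover $X$
by finitely many balls which are so small that
\begin{equation}\label{E:close}
\sup_{\R^n}\bigl\|D\bigl(h(x')h(x)^{-1}\bigr)-I\bigr\|\le\tfrac12
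\end{equation}
whenever $x$ and $x'$ lie in the same lift of a ball. Choose a subordinate
smooth partition of unity in which one function equals $1$ near $x_*$. Lift
it to a partition of unity $(\varphi_\nu)$ on $\widetilde X$. Let $g_\nu$ be
the value of $h$ at the centre of the lifted ball with index $\nu$, and put
$h'=\sum_\nu\varphi_\nu g_\nu$.

Convex combinations commute with composition on the right. Therefore
$h_\lambda=(1-\lambda)h+\lambda h'$ satisfies the equivariance condition for
$0\le\lambda\le1$. By \eqref{E:close} the derivative of
$h_\lambda(x)h(x)^{-1}$ is everywhere within $1/2$ of $I$. This $C^r$ map is
the identity outside a fixed compact set, so it belongs to $G$. Hence
$h_\lambda(x)\in G$. Properties (a) and (b) hold by construction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:gen}]
By the Hurewicz theorem a class in $H_{n+m}(\BG)$ is represented by a map
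$S^{n+m}\to\BG$. Its adjoint $S^m\to\Omega^n\BG$ defines an element of the
framed bordism group of $\Omega^n\BG$. By Theorem~\ref{T:MT}(a) and the
Atiyah--Hirzebruch spectral sequence, $\alpha$ induces an isomorphism in
framed bordism. So the given class is the image under \eqref{E:susp} of the
class of a closed stably parallelizable $m$-manifold $X\to\overline{BG}$.
Since we only need generators, we may take $X$ connected. The class is then
$\Delta(\F,\F_0)$, where $\F$ is defined by a map $h$ as in
\eqref{E:equiv}. We may assume that $h$ has the properties of
Lemma~\ref{L:smooth}.

Let $N=X\setminus\{x_*\}$. This manifold has the homotopy type of a complex
of dimension less than $m$. Its tangent bundle is stably trivial of rank
$m$, hence trivial. An open parallelizable $m$-manifold immerses in $\R^m$
\cite{Hir}. Fix such an immersion and put
\[
A_i(x,y):=\bigl(\p_{x_i}h(x)\bigr)\bigl(h(x)^{-1}(y)\bigr)
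=\sum_\nu\p_{x_i}\varphi_\nu(x)\;g_\nu\bigl(h(x)^{-1}(y)\bigr).
\]
By \eqref{E:equiv} this does not depend on the lift of $x$ to
$\widetilde X$.

The map $\Phi(x,y)=(x,h(x)(y))$ is a $C^r$ diffeomorphism. Thus
$h(x)^{-1}(y)$ is of class $C^r$ in $(x,y)$, and so is $A_i$. The fields
$\p_{x_i}+A_i=\Phi_*\p_{x_i}$ commute. Finally, $A_i$ vanishes for $y$
outside a compact set and for $x$ near $x_*$. Hence $A$ is a flat potential,
and $\F_A$ is the restriction of $\F$ to $N\times\R^n$. By
Lemma~\ref{L:diff}(a) we have $\Delta(\F,\F_0)=\pm[A]$.
\end{proof}

\subsection{A family of boxes in a torus}

For the rest of this section fix a flat potential $A$ on $N$, and assume
$(r-1)(m+1)<n$. Put
\begin{equation}\label{E:const}
d=m+1,\qquad c=\frac dn,\qquad \kappa=1-(r-1)c .
\end{equation}
The assumption says that $\kappa>0$. In particular $d<n$. Define diagonal
$n\times n$ matrices
\[
H=\operatorname{diag}(\underbrace{1-c,\dots,1-c}_{d},
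\underbrace{-c,\dots,-c}_{n-d}),\qquad L_t=e^{tH}.
\]
The trace of $H$ is $d-cn=0$, so $\det L_t=1$.

Choose a compact set $K\subset N$ and a cube $Q=(-b,b)^n$ such that all
$A_i$ are supported in $K\times Q$. Choose a smooth vector field $V$ with
compact support in $2Q$ such that
\begin{equation}\label{E:V}
V(y)=Hy\qquad\text{for } y\in Q .
\end{equation}

\begin{lemma}\label{L:lattice}
There is a lattice $\Lambda\subset\R^n$ such that for every $t\in\R$ the
projection $\R^n\to\R^n/\Lambda$ is injective on $L_t(2Q)$.
\end{lemma}

\begin{proof}
Take a totally real number field of degree $n$, for instance a subfield of
$\Q(\cos(2\pi/p))$ for a prime $p\equiv1\bmod 2n$. Its $n$ real embeddings
map the ring of integers onto a lattice $\Lambda_0\subset\R^n$. The product
of the coordinates of a nonzero vector in $\Lambda_0$ is a norm, hence a
nonzero integer. Let $\Lambda=5b\,\Lambda_0$. For nonzero $v\in\Lambda$ we
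get $|v_1\cdots v_n|\ge(5b)^n$. If $v$ is the difference of two points of
$L_t(2Q)$, then $|v_1\cdots v_n|\le(4b)^n\det L_t=(4b)^n$.
\end{proof}

We write $T=\R^n/\Lambda$, with local coordinates $\theta_1,\dots,\theta_n$.

\subsection{The foliation over the cone}

Consider the manifold
\[
W=N\times\R\times T,\qquad\text{with points }(x,s,\theta).
\]
It has dimension $n+d$. On $W_+=\{s>0\}$ we also use the coordinate
$t=1/s$. Define
\[
u(x,t)=e^t\,(x_1,\dots,x_m,1,0,\dots,0)\in\R^n .
\]
The functions $u_1,\dots,u_d$ are local coordinates on
$N\times(0,\infty)$. Their coordinate vector fields are
\begin{equation}\label{E:Y}
Y_i=e^{-1/s}\p_{x_i}\quad(i\le m),\qquad
Y_d=-e^{-1/s}\Bigl(s^2\p_s+\sum_{i=1}^m x_i\p_{x_i}\Bigr).
\end{equation}
Extended by zero to $s\le0$, they are smooth. Hence
\[
E_i=Y_i+\p_{\theta_i},\qquad i=1,\dots,d,
\]
are smooth, commuting and pointwise independent vector fields on all of $W$.
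For $s\le0$ they span a linear foliation on each torus. On $W_+$ they are
tangent to the level sets of the map $\theta-u:W_+\to T$.

We insert $A$ into a tube around one of these level sets. By
Lemma~\ref{L:lattice} the map
\begin{equation}\label{E:tube}
j:N\times(0,\infty)\times 2Q\to W_+,\qquad
j(x,t,y)=\bigl(x,\,1/t,\,u(x,t)+L_ty\bigr),
\end{equation}
is an open embedding. We call its image the \emph{tube}, and $(x,t,y)$ the
\emph{tube coordinates}. For $0\le\lambda\le1$ put
\begin{equation}\label{E:a}
a_i=\lambda A_i\quad(i\le m),\qquad a_d=V-\lambda\sum_{i=1}^m x_iA_i .
\end{equation}
Let $\xi_i=\sum_{k=1}^n\xi_i^k\,\p_{\theta_k}$ be the vector field on $W_+$
which vanishes outside the tube and has the components
\begin{equation}\label{E:xi}
(\xi_i^1,\dots,\xi_i^n)=e^{-t}L_t\,a_i(x,y)
\qquad\text{at the point } j(x,t,y).
\end{equation}
The $a_i$ vanish for $y$ outside a fixed compact subset of $2Q$. Therefore
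$\xi_i$ is of class $C^r$ on $W_+$. Define a field of $d$-planes on $W$ by
\[
\D_\lambda=
\begin{cases}
\langle E_1+\xi_1,\dots,E_d+\xi_d\rangle,& s>0,\\
\langle E_1,\dots,E_d\rangle,& s\le0 .
\end{cases}
\]
On $W_+$ it is complementary to the tori, because the $Y_i$ are independent
there.

\begin{lemma}\label{L:invol}
For $\lambda=0$ and $\lambda=1$ the plane field $\D_\lambda$ is involutive on
$W_+$.
\end{lemma}

\begin{proof}
The supports of the $\xi_i$ are closed in $W_+$ and lie in the tube. So it
suffices to work in tube coordinates. The fields $E_i$ annihilate
$\theta-u=L_ty$. In tube coordinates they are therefore
\[
E_i=e^{-t}\p_{x_i}\quad(i\le m),\qquad
E_d=e^{-t}\Bigl(\p_t-Hy-\sum_i x_i\p_{x_i}\Bigr),
\]
where $Hy$ is read as a vector field in $y$. Moreover $\xi_i=e^{-t}a_i$.
Hence
\begin{equation}\label{E:intube}
\begin{aligned}
E_i+\xi_i&=e^{-t}(\p_{x_i}+\lambda A_i)\qquad(i\le m),\\
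E_d+\xi_d&=e^{-t}\Bigl(\p_t+(V-Hy)-\sum_i x_i(\p_{x_i}+\lambda A_i)\Bigr).
\end{aligned}
\end{equation}
Thus $\D_\lambda$ is spanned by the fields $\p_{x_i}+\lambda A_i$ and
$\p_t+(V-Hy)$. For $\lambda\in\{0,1\}$ the first $m$ of them commute by
\eqref{E:flat}. They also commute with the last one. Indeed, $A_i$ does not
depend on $t$ and is supported in $K\times Q$, whereas $V-Hy$ does not depend
on $x$ and vanishes on $Q$.
\end{proof}

\subsection{Closing the end}

The fields $\xi_i$ need not extend in class $C^r$ across $s=0$. To see that
the plane field does, we change its frame. Let
\[
P=(\xi_i^k)_{1\le i,k\le d},\qquad
\eta_i=\sum_{k>d}\xi_i^k\,\p_{\theta_k}.
\]
Write $E$, $Y$, $\xi$, $\eta$ for the columns of $d$ vector fields with these
entries, and $\p'$ for the column
$(\p_{\theta_1},\dots,\p_{\theta_d})$. Then $E+\xi=(I+P)\p'+Y+\eta$. Where
$I+P$ is invertible, we obtain
\begin{equation}\label{E:Z}
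(I+P)^{-1}(E+\xi)=E+Z,\qquad Z:=(I+P)^{-1}(\eta-PY).
\end{equation}
In the following, $\p^\beta$ denotes a partial derivative of order $|\beta|$
in the coordinates $(x,s,\theta)$.

\begin{claim}\label{C:est}
Let $N'\subset N$ be open and relatively compact. There are $s_0>0$ and
$C>0$, independent of $\lambda\in[0,1]$, with the following property. On
$N'\times(0,s_0)\times T$ the matrix $I+P$ is invertible, and every
coefficient $z$ of $Z$ with respect to $\p_{x_i},\p_s,\p_{\theta_k}$ satisfies
\[
|\p^\beta z|\le C\,s^{-C}e^{-\kappa/s},\qquad|\beta|\le r .
\]
\end{claim}

The claim is proved in the appendix.

\begin{proposition}\label{P:fol}
(a) The plane field $\D_\lambda$ is of class $C^r$ on $W$, and it is jointly
continuous in $\lambda$ and the point. On $\{s\le1\}$ it is independent of
$\lambda$ outside the compact set $K\times[0,1]\times T$.

(b) The plane fields $\D_0$ and $\D_1$ are tangent to $C^r$ foliations $\G_0$
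and $\G_1$ of codimension $n$ on $W$.
\end{proposition}

\begin{proof}
Since $\kappa>0$, all derivatives of $Z$ up to order $r$ tend to zero as
$s\to0$. The convergence is locally uniform in $(x,\theta)$ and uniform in
$\lambda$. So the extension of $Z$ by zero to $s\le0$ is of class $C^r$, and
it is jointly continuous. By \eqref{E:Z} the fields $E+Z$ are a frame of
$\D_\lambda$ near $s=0$. The last statement of (a) follows from \eqref{E:a},
because $A$ vanishes for $x\notin K$.

Let $\lambda\in\{0,1\}$. The plane field is involutive for $s>0$ by
Lemma~\ref{L:invol}, and for $s<0$ because the $E_i$ commute. The brackets of
a local $C^r$ frame are continuous, so it is involutive everywhere. By the
Frobenius theorem an involutive plane field of class $C^r$ has foliation
charts of class $C^r$.
\end{proof}

\subsection{Framings and the end of the proof}

\begin{proof}[Proof of Theorem~\ref{T:vanish}]
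Let $W_1=N\times(-\infty,1]\times T$. This is an oriented manifold with
boundary $\p W_1=\{s=1\}$. The normal bundles of the plane fields
$\D_\lambda$ form a vector bundle $\nu$ over $W_1\times[0,1]$. Along $\p W_1$
each $\D_\lambda$ is complementary to the tori. Hence the constant vector
fields on $T$ given by the columns of $L_1$ frame $\nu$ over
$\p W_1\times[0,1]$.

We extend this framing in two steps. First extend it over $W_1\times\{0\}$.
This is possible because $\p W_1$ is a deformation retract of $W_1$. Next
triangulate $W_1$, and let $U$ be the union of the closed simplices which
miss $K\times[0,1]\times T$. The complement of $U$ is relatively compact.
Over $U$ the plane field does not depend on $\lambda$, and we use the framing
at $\lambda=0$ for all $\lambda$. These choices agree where they overlap, so
they frame $\nu$ over
\[
\bigl(W_1\times\{0\}\bigr)\cup\bigl((\p W_1\cup U)\times[0,1]\bigr).
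\]
This subcomplex is a deformation retract of $W_1\times[0,1]$. Therefore the
framing extends to all of $\nu$. Restricting to $\lambda=1$ and $\lambda=0$
makes $\G_1$ and $\G_0$ into framed structures on $W_1$ which coincide
outside a compact set. By Lemma~\ref{L:diff}(b),
\begin{equation}\label{E:zero}
\Delta\bigl(\G_1|_{\p W_1},\,\G_0|_{\p W_1}\bigr)=0 .
\end{equation}

It remains to identify this class. Both foliations are transverse to
$\p W_1$. The induced foliations are spanned by the fields $E_i+\xi_i$ with
$i\le m$. The map $(x,y)\mapsto j(x,1,y)$ identifies $N\times2Q$ with an open
subset of $\p W_1$, and the two framed structures coincide outside a compact
part of this subset. On $N\times 2Q$ they are $\F_A$ and $\F_0$, by
\eqref{E:intube}. The columns of $L_1$ correspond to
$\p_{y_1},\dots,\p_{y_n}$, so the framings agree as well. Apply
Lemma~\ref{L:diff}(a) to the inclusions of $N\times2Q$ in $\p W_1$ and in
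$N\times\R^n$. It shows that the left side of \eqref{E:zero} is $\pm[A]$.
\end{proof}

\begin{remark}
The inequality $\kappa>0$ enters only through the decay in
Claim~\ref{C:est} and through its consequence $d<n$. The factor $m+1$ in it
is the dimension of the cone. For $r=2$ and $m=n-1$ we have $\kappa=0$. This
is why the construction stops at degree $2n-2$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An application: diffeomorphism groups made discrete}\label{S:groups}

In this section and the next, $n\ge r\ge2$ and $\ell$ is given by
\eqref{E:ell}.

\begin{theorem}\label{T:groups}
Let $M$ be a closed $n$-manifold or $\R^n$. Then
\[
H_k\bigl(B\Diff_c^r(M)^\delta\bigr)\longrightarrow H_k\bigl(B\Diff_c^r(M)\bigr)
\]
is bijective for $k\le\ell$ and surjective for $k=\ell+1$. In class $C^2$ it
is bijective for $k\le n-2$ and surjective for $k=n-1$.
\end{theorem}

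\begin{proof}
By Theorem~\ref{T:main} the space $\Omega^n\BG$ is $\ell$-connected. By
obstruction theory, so is the space of sections of a fibration with fibre
$\BG$ over a closed $n$-manifold. Theorem~\ref{T:MT} now shows that the
homotopy fibre $\overline{B\Diff_c^r(M)}$ has no reduced homology in degrees
$\le\ell$. The assertion follows from the Serre spectral sequence.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An application: plane fields and Pontryagin classes}\label{S:planes}

Thurston's existence theorem \cite{ThFol} says the following. A plane field
of codimension $n\ge2$ on a closed manifold is homotopic to the tangent field
of a $C^r$ foliation if its normal bundle is isomorphic to the normal bundle
of a $C^r$ Haefliger structure.

\begin{theorem}\label{T:planes}
(a) Let $(r-1)p<n$. Then every field of $p$-planes on a closed manifold of
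dimension $n+p$ is homotopic to the tangent field of a $C^r$ foliation. For
$r=2$ the condition is $p<n$.

(b) The map $H^k(BO(n);\Q)\to H^k(B\Gamma_n^2;\Q)$ is bijective for
$k\le2n-2$ and injective for $k=2n-1$.
\end{theorem}

\begin{proof}
Let $M$ be the manifold in (a). The obstructions to lifting the normal
bundle to $B\Gamma_n^r$ lie in the groups $H^{k+1}(M;\pi_k(\BG))$, with local
coefficients. These groups vanish for $k\le n+\ell$ by
Theorem~\ref{T:main}. They vanish for larger $k$ because
$\dim M\le n+\ell+1$. Thurston's theorem now gives (a). Part (b) holds
because the homotopy fibre of $B\Gamma^2_n\to BO(n)$ is $(2n-2)$-connected.
\end{proof}

By Bott's theorem \cite{Bott}, rational polynomials in the Pontryagin classes
of the normal bundle vanish in degrees above $2n$. Part (b) shows that in
class $C^2$ there is no universal relation among these classes in degrees
below $2n$.

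%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Estimates at the end of the cone}

Here we prove Claim~\ref{C:est}. We work on $N'\times(0,s_0)\times T$ with
$s_0\le1$, so that $t=1/s>1$. The functions $x_i$ are bounded there. For
$\mu\in\R$ let $S^\mu$ be the space of $C^r$ functions $f$ for which there is
a constant $C$ with
\[
|\p^\beta f|\le C\,t^C e^{(c|\beta|-\mu)t},\qquad|\beta|\le r .
\]
The Leibniz rule gives $S^\mu\cdot S^{\mu'}\subset S^{\mu+\mu'}$. Polynomials
in $x$ and $s$ belong to $S^0$. Since $\p_st=-t^2$, we have
$e^{-\mu t}\in S^\mu$. By \eqref{E:Y} the coefficients of the fields $Y_i$
therefore belong to $S^1$.

\begin{lemma}\label{L:symbol}
Let $a$ be a $C^r$ function on $N\times2Q$ which vanishes for $y$ outside a
compact subset of $2Q$. Let $f$ be equal to $a(x,y)$ at $j(x,t,y)$ and to
zero outside the tube. Then $f\in S^0$.
\end{lemma}

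\begin{proof}
Locally $y=L_t^{-1}(\theta-u)$. Hence the coordinate fields of $(x,s,\theta)$
take the following form in tube coordinates:
\begin{align*}
\p_{\theta_k}&\ \longmapsto\ e^{(c-1)t}\p_{y_k}\quad(k\le d),\qquad\qquad
\p_{\theta_k}\ \longmapsto\ e^{ct}\p_{y_k}\quad(k>d),\\
\p_{x_i}&\ \longmapsto\ \p_{x_i}-e^{ct}\p_{y_i},\\
\p_s&\ \longmapsto\ -t^2\Bigl(\p_t-\sum_{k=1}^n(Hy)_k\,\p_{y_k}
-e^{ct}\sum_{i=1}^m x_i\p_{y_i}-e^{ct}\p_{y_d}\Bigr).
\end{align*}
By induction on $|\beta|\le r$, the derivative $\p^\beta f$ is a finite sum
of terms
\[
q(t,x,y)\,e^{\sigma t}\,a'(x,y).
\]
Here $q$ is a polynomial, $\sigma\le c|\beta|$, and $a'$ is a partial
derivative of $a$ of order at most $|\beta|$. The functions $x_i$, $y_k$ and
$a'$ are bounded on $N'\times2Q$. This proves the lemma.
\end{proof}

The diagonal entries of $e^{-t}L_t$ are $e^{-ct}$ in the first $d$ places and
$e^{-(1+c)t}$ in the others. So \eqref{E:xi} and Lemma~\ref{L:symbol} give
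\[
\xi_i^k\in S^{c}\quad(k\le d),\qquad\qquad \xi_i^k\in S^{1+c}\quad(k>d).
\]
The constants can be chosen independently of $\lambda$, because $a_i$ is an
affine function of $\lambda$. Thus the entries of $P$ lie in $S^c$, and the
coefficients of both $\eta$ and $PY$ lie in $S^{1+c}$.

In particular $P\to0$ uniformly as $s\to0$. Choose $s_0$ so small that
$\|P\|\le1/2$. Then $(I+P)^{-1}$ exists and has norm at most $2$. A derivative
of order $k$ of $(I+P)^{-1}$ is a finite sum of products, whose factors are
$\pm(I+P)^{-1}$ and derivatives of $P$ with orders adding up to $k$. Hence the
entries of $(I+P)^{-1}$ lie in $S^0$.

It follows that every coefficient $z$ of $Z=(I+P)^{-1}(\eta-PY)$ lies in
$S^{1+c}$. For $|\beta|\le r$ we obtain
\[
|\p^\beta z|\le C\,t^Ce^{(cr-1-c)t}=C\,s^{-C}e^{-\kappa/s},
\]
which is Claim~\ref{C:est}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
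\end{document}
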